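\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathcal G}
\newcommand{\DD}{\mathcal D}
\newcommand{\EG}{\mathbb E_{\mathcal G}}
\newcommand{\one}{\mathbf 1}
\newcommand{\tO}{\widetilde O}
\newcommand{\T}{\mathsf T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\med}{med}

\begin{document}

\title[Edge fluctuations for Erd\H os--R\'enyi graphs]{Edge eigenvalue fluctuations for Erd\H os--R\'enyi graphs down to the critical degree}
\author{Claude}
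\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the extreme nontrivial adjacency eigenvalues of the Erd\H os--R\'enyi graph $G(N,d/N)$. Their fluctuations are known to be Gaussian when $N^{\epsilon}\le d\le N^{1/3-\epsilon}$. Below $d_\star:=\log N/(\log4-1)$ they are instead created by vertices of large degree. We treat the range in between. Assuming $(1+\kappa)d_\star\le d\le N^{o(1)}$ for some $\kappa>0$, we show that the second largest and the smallest eigenvalue, centered by their medians, are asymptotically normal with variance $2/N$. The fluctuation is that of the average degree. We also show that the eigenvalue spacings near the edge follow the square-root law, at the level of exponents, down to the scale $N^{-2/3}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model and main results}
Two effects compete in the spectrum of a large sparse random graph. Averaging over many neighbors makes the adjacency matrix resemble a Wigner matrix, while the irregularity of the degrees acts as a random potential. The competition is strongest at the spectral edge, which controls expansion and the performance of spectral algorithms. For the Erd\H os--R\'enyi graph, the law of the edge is understood when the degree is a power of the number of vertices, and also when it lies below a logarithmic threshold. This article concerns the degrees between these two regimes.

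Let $A$ be the adjacency matrix of the random graph on $\{1,\dots,N\}$ in which each pair of distinct vertices is joined independently with probability $p:=d/N$. Write $\lambda_1\ge\dots\ge\lambda_N$ for its eigenvalues. The largest is close to $d$ and plays no role here. We list the others from the two edges inward:
\begin{equation}
\lambda_k^+:=\lambda_{k+1}\qquad\text{and}\qquad\lambda_k^-:=-\lambda_{N+1-k}.
\end{equation}
All limits are taken as $N\to\infty$, under the following condition on $d=d(N)$.

\begin{assumption}\label{ass}
There is $\kappa>0$ such that
\begin{equation}
d\ge(1+\kappa)\,d_\star,\qquad\text{where }d_\star:=\frac{\log N}{\log 4-1}.
\end{equation}
Moreover, $\log d=o(\log N)$.
\end{assumption}

It is known that $\lambda_1^\pm=(2+o(1))\sqrt d$ in this range~\cite{ADK1,TY}. Our first result describes the eigenvalues near the edge on much finer scales.

\begin{theorem}\label{thm-spacing}
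Under Assumption~\ref{ass}, for either sign and each $\theta\in(0,1)$,
\begin{equation}
\frac{\log\bigl(\lambda_1^\pm-\lambda^\pm_{\lfloor N^\theta\rfloor}\bigr)}{\log N}\longrightarrow-\frac23(1-\theta)\qquad\text{in probability}.
\end{equation}
\end{theorem}

In particular, any fixed number of extreme eigenvalues lie within $N^{-2/3+o(1)}$ of each other. Our main result shows that this cluster as a whole moves on the larger scale $N^{-1/2}$, with a Gaussian law.

\begin{theorem}\label{thm-clt}
Under Assumption~\ref{ass}, for either sign,
\begin{equation}
\sqrt{N/2}\,\bigl(\lambda_1^\pm-\med(\lambda_1^\pm)\bigr)
\end{equation}
converges in law to a standard normal random variable. Here $\med$ denotes any median.
\end{theorem}

He and Knowles~\cite{HK} proved Gaussian fluctuations for $N^\epsilon\le d\le N^{1/3-\epsilon}$. Along a subsequence, $\log d/\log N$ either tends to zero or stays bounded away from zero. The two results therefore cover all degrees from $(1+\kappa)d_\star$ to $N^{1/3-\kappa}$. Neither $d_\star$ nor the exponent $1/3$ can be improved; see Section~\ref{sec2}.

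\begin{remark}
We center by the median because, close to the threshold, a graph contains a vertex of degree well above $2d$ with a probability that is only a small negative power of $N$. We make no attempt to control the effect of such graphs on the mean. We also do not treat the window $d=(1+o(1))d_\star$, or compute the median.
\end{remark}

\subsection{Key underlying idea}
Our starting point is the method of Biskup, Fukushima and K\"onig~\cite{BFK} for Anderson Hamiltonians. They expose the disorder one variable at a time and compute the resulting martingale increments of an eigenvalue by finite-rank perturbation theory. They then show that the coefficient of each variable is asymptotically deterministic. This reduces the eigenvalue to a sum of independent terms, with no need to know its mean to the precision of the fluctuations. Here the sum in question is the average degree $\bar d:=N^{-1}\sum_{i,k}A_{ik}$.

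\begin{theorem}\label{thm-linear}
Suppose Assumption~\ref{ass} holds and let $\theta\in(0,1/4)$. For either sign there are numbers $L_N^\pm$ such that
\begin{equation}
\sqrt N\max_{1\le k\le N^\theta}\Bigl|\lambda_k^\pm-L_N^\pm-\frac{\bar d-\E\bar d}{\sqrt d}\Bigr|\longrightarrow0\qquad\text{in probability}.
\end{equation}
\end{theorem}

We explain informally what has to be added to the method. Let $H$ be the centered adjacency matrix divided by $\sqrt d$, and let $u$ be its top eigenvector. Inserting the edge $ik$ moves the top eigenvalue by about
\begin{equation}\label{heur}
2d^{-1/2}u_iu_k+d^{-1}\bigl(u_i^2r_k+u_k^2r_i\bigr),
\end{equation}
where $r_i\approx1$ is a diagonal entry of the reduced resolvent. If $u_i^2$ could be replaced by $1/N$, the second term would equal $2/(Nd)$ for every edge, as Theorem~\ref{thm-linear} requires. But $u_i^2$ is not concentrated, and the first term in \eqref{heur} is larger than the second by a factor $\sqrt d$.

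We therefore replace the top eigenvalue by the point $E$ above the spectrum at which $R:=(E-H)^{-1}$ satisfies $N^{-1}\tr R^2=B$, with $B$ slightly below $N^{1/3}$. This turns $uu^\T$ in \eqref{heur} into $R^3/\tr R^3$. Both difficulties disappear if many eigenvalues contribute to $\tr R^3$.

To show that they do, we use the exact identity
\begin{equation}\label{wronski}
\sum_i\Bigl((R^3)_{ii}-\frac{(R^2)_{ii}^2}{R_{ii}}\Bigr)=\sum_{i,k}H_{ik}\,\frac{(R^2)_{ii}(R^3)_{ik}-(R^3)_{ii}(R^2)_{ik}}{R_{ii}}.
\end{equation}
It follows at once from $(HR^n)_{ii}=E(R^n)_{ii}-(R^{n-1})_{ii}$ for $n=2,3$. The right side is antisymmetric in $R^2$ and $R^3$. When we evaluate it by the same one-edge perturbation, its largest terms cancel to all orders in $1/d$. What remains is the relation $N^{-1}\tr R^3\approx B^3$, which characterizes a square-root edge. The position of the edge never enters.

\subsection{Outline}
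Section~\ref{sec2} discusses earlier work. Section~\ref{sec3} gives a priori bounds on the resolvent; this is where the constant in $d_\star$ arises. Section~\ref{sec4} evaluates \eqref{wronski} and proves Theorem~\ref{thm-spacing}. Theorems~\ref{thm-clt} and~\ref{thm-linear} are proved in Section~\ref{sec5}.

\section{Related work}\label{sec2}

\subsection{Polynomial degrees}
Tracy--Widom fluctuations were proved for $d\ge N^{2/3+\epsilon}$ by Erd\H os, Knowles, Yau and Yin~\cite{EKYY}, and for $d\ge N^{1/3+\epsilon}$ by Lee and Schnelli~\cite{LS}. Huang, Landon and Yau~\cite{HLY} discovered that Gaussian fluctuations, driven by the number of edges, take over for $N^{2/9}\ll d\ll N^{1/3}$. He and Knowles~\cite{HK}, whose result is the closest to ours, extended this to $d\ge N^\epsilon$. Under the same restriction, Lee~\cite{Lee} and Huang and Yau~\cite{HY} identified further random shifts of the edge, and \cite{HY} recovers the Tracy--Widom law once these are removed.

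These papers locate the edge through a self-consistent equation expanded to a fixed order in $1/d$. A precision of $N^{-1/2}$ calls for about $\log N/\log d$ orders, a number that diverges under Assumption~\ref{ass}.

\subsection{Logarithmic degrees}
Benaych-Georges, Bordenave and Knowles~\cite{BBK} showed that $\lambda_1^\pm\le(2+o(1))\sqrt d$ for $d\gg\log N$. The threshold $d_\star$, at which the maximal degree equals $(2+o(1))d$, was found by Alt, Ducatez and Knowles~\cite{ADK1} and by Tikhomirov and Youssef~\cite{TY}. For $d\sim a\,d_\star$ with $a\in(0,1)$, the extreme eigenvalues leave the bulk and have Poisson statistics, and their eigenvectors are localized~\cite{ADK2}. Above the threshold, local laws and complete delocalization are available~\cite{HKM,ADK3,ADK4}. We know of no earlier limit law for the edge under Assumption~\ref{ass}.

\subsection{Origin of the tools}
The martingale scheme of~\cite{BFK} has since been applied to unbounded potentials~\cite{BFK2}, and eigenvalue fluctuations have also been studied for perforated domains~\cite{BF}. Our point $E$ is a variant of the barrier of Batson, Spielman and Srivastava~\cite{BSS}. It does the smoothing that sums of eigenvalues do in~\cite{BFK}. Lemma~\ref{lem-parts} is a Bernoulli form of the integration by parts that is standard in random matrix theory~\cite{KKP}. The split into typical and atypical neighbors in Lemma~\ref{lem-diag} follows~\cite{ADK3}. The cancellation in \eqref{wronski} is motivated by the stability analysis of the cavity recursion, which goes back to Abou-Chacra, Anderson and Thouless~\cite{AAT}.

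\section{Resolvent estimates}\label{sec3}

\subsection{Notations}
Assumption~\ref{ass} is in force from now on, and $N$ is large. Fix a sign and set
\[
h:=\pm d^{-1/2},\qquad H:=h\,(A-p\one\one^\T),
\]
where $\one$ is the vector of ones. Let $\mu_1\ge\dots\ge\mu_N$ be the eigenvalues of $H$. By interlacing,
\begin{equation}\label{interlace}
\mu_{k+1}\le d^{-1/2}\lambda_k^\pm\le\mu_k .
\end{equation}

Write $\Av_i:=N^{-1}\sum_i$ and $\Av_{ik}:=N^{-2}\sum_{i,k}$. For real $z>\mu_1$, the matrix $R:=(z-H)^{-1}$ is positive definite. We put $\eta:=z-\mu_1$ and
\[
r_i:=R_{ii},\qquad b_i:=(R^2)_{ii},\qquad c_i:=(R^3)_{ii},
\]
and we let $m$, $b$, $c$ be the averages of $r_i$, $b_i$, $c_i$ over $i$. The spectral theorem gives
\begin{equation}\label{basic}
\partial_zb=-2c,\qquad b^2\le mc,\qquad b\le m/\eta,\qquad c\le b/\eta,\qquad \eta^{-2}\le Nb.
\end{equation}

The symbols $C$ and $O(\cdot)$ involve constants that do not depend on $N$. We write $X\lesssim Y$, or $X=\tO(Y)$, if $|X|\le N^{o(1)}Y$ with a deterministic factor $N^{o(1)}$ that is uniform in all indices. Note that $d\lesssim1$.

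For $a>1$, the Chernoff bound reads $\PP(\deg(i)\ge ad)\le e^{-d(a\log a-a+1)}$. At $a=2$ the right side is at most $N^{-1-\kappa}$. Hence there are $\sigma,\sigma'\in(0,1)$ such that
\begin{equation}\label{degree}
\PP\bigl(\deg(i)>(2-\sigma)d-1\bigr)\le N^{-1-\sigma'}.
\end{equation}
Let $\DD$ be the event that all degrees are at most $(2-\sigma)d$. Then $\PP(\DD)\to1$.

We use one result from the literature on sparse matrices. By~\cite[Theorem~5.2]{LR}, for each $D>0$ there is $C$ such that $\PP(\|A-\E A\|>C\sqrt d)\le N^{-D}$ whenever $d\ge\log N$. We may thus fix $C_0$ with $\PP(\|H\|>C_0)\le N^{-12}$. Define
\[
I:=[\mu_1+N^{-3/4},\,C_0+2]\qquad\text{and}\qquad M:=2/\sigma .
\]

\subsection{Regularity bounds}
We first control the diagonal of $R$.

\begin{lemma}\label{lem-diag}
On $\DD$, outside an event of probability $N^{-11}$, we have $\|H\|\le C_0$ and, for all $z\in I$ and all $i$,
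\begin{gather}
C^{-1}\le r_i\le M,\qquad m\le1+O(d^{-1/4}),\label{diag1}\\
z-m=m^{-1}+O(d^{-1/2}),\qquad \Av_i(r_i-m)^2=O(d^{-1}).\label{diag2}
\end{gather}
\end{lemma}

\begin{proof}
The lower bound on $r_i$ follows from $\|H\|\le C_0$. Since $|\partial_zr_i|\le N^{3/2}$ on $I$, it suffices to work on the grid $N^{-3}\mathbb Z\cap[-C_0,C_0+2]$.

Fix a grid point $z$ and a vertex $i$. Let $X$ be the resolvent of $H$ with row and column $i$ removed, and let $\xi:=(H_{ki})_{k\ne i}$. Then $\xi$ is independent of $X$. For $z>\mu_1$, the Schur complement formula gives
\begin{equation}\label{schur}
r_i^{-1}=z-H_{ii}-\langle\xi,X\xi\rangle,\qquad r_k=X_{kk}+r_i(X\xi)_k^2\quad(k\ne i).
\end{equation}

Condition on $X$, and suppose that $0<X\le N^{3/4}$ and $\max_kX_{kk}\le2M$. Then $\sum_lX_{kl}^2\le2MN^{3/4}$ for each $k$. Call $k\ne l$ \emph{close} if $|X_{kl}|>N^{-1/16}$. Each $k$ is close to at most $2MN^{7/8}$ vertices. The probability that some $k$ is close to $L$ neighbors of $i$ is thus at most $N(2MN^{7/8}p)^L$. The probability that the neighbors of $i$ contain $L$ disjoint close pairs is at most $(2MN^{15/8}p^2)^L$. Both are below $N^{-20}$ for a large constant $L$.

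Outside these events there are at most $2L^2$ close pairs among the neighbors of $i$. On $\DD$, the sum of $|X_{kl}|$ over distinct neighbors $k,l$ of $i$ is then $O(1)$. Also $p|(X\one)_k|=O(dN^{-1/8})$ by Cauchy--Schwarz. Hence
\begin{equation}\label{quad}
\langle\xi,X\xi\rangle=\frac1d\sum_{k\sim i}X_{kk}+O(d^{-1}),\qquad (X\xi)_k=O(d^{-1/2})\ \text{ for }k\sim i.
\end{equation}

Next let $\alpha:=\sigma/(8+8M)$. If $S:=\{k\colon X_{kk}>1+\alpha\}$ has at most $\varphi N$ elements, then $i$ has at least $\alpha d$ neighbors in $S$ with probability at most $(e\varphi/\alpha)^{\alpha d}$. We fix $\varphi>0$ so small that this is below $N^{-20}$. We now discard all these exceptional events, for all $z$ and $i$, as well as $\{\|H\|>C_0\}$.

We descend through the grid points of $I$. At the highest one, $\max_ir_i\le1$. Suppose that $\max_ir_i\le2M$ at $z$, and hence at all higher points. By \eqref{schur} and interlacing, $X$ satisfies the conditions above for every $i$. Since $d^{-1}\sum_{k\sim i}r_k=m+h(Hr)_i$, where $r:=(r_i)_i$, \eqref{schur} and \eqref{quad} yield
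\[
1=r_i(z-m)-r_i\,h(Hr)_i+O(d^{-1}).
\]
As $\Av_i(Hr)_i^2=O(1)$, averaging over $i$ gives the first part of \eqref{diag2}. Multiplying the display by $m$ then gives the second part.

In particular, $z\ge2-o(1)$. If $m>1$ at $z$, let $z_1\ge z$ be the highest grid point where $m>1$. At $z_1$ we have $m\le1+N^{-3/2}$, so $z_1\le2+O(d^{-1/2})$. At $z$ we then have $m+m^{-1}\le2+O(d^{-1/2})$. This proves the bound on $m$ in \eqref{diag1}.

It follows that only $o(N)$ vertices have $r_k>1+\alpha$. Since $X_{kk}\le r_k$, we get $|S|\le\varphi N$ for every $i$. Therefore
\[
r_i^{-1}\ge2-(2-\sigma)(1+\alpha)-2M\alpha-o(1)\ge\tfrac34\sigma-o(1),
\]
and so $r_i\le\frac34M$. The bound $\max_ir_i\le2M$ thus holds at the next grid point of $I$, and the induction continues.
\end{proof}

The next lemma takes the place of eigenvector delocalization.

\begin{lemma}\label{lem-deloc}
On $\DD$, outside an event of probability $N^{-10}$, the conclusions of Lemma~\ref{lem-diag} hold and
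\begin{equation}\label{deloc}
b_i\lesssim b\quad\text{and}\quad c_i\lesssim c\qquad\text{for all $i$ and all $z\in I$}.
\end{equation}
\end{lemma}

\begin{proof}
Fix a grid point $z$. A superscript $T$ indicates that the rows and columns in a set $T$ have been removed from $H$. Traces are still normalized by $N$. Let $\mathcal E_T$ be the event that $z>\mu_1^T$ and $\max_kr_k^T\le M$. Take $i\notin T$ and put $U:=T\cup\{i\}$. By \eqref{schur} and interlacing, $\mathcal E_T\subset\mathcal E_U$, and on $\mathcal E_T$ we have $b^U\le b^T$ and $c^U\le c^T$.

Let $X:=R^U$, $\xi:=(H_{ki})_{k\notin U}$ and $u:=1+\langle\xi,X^2\xi\rangle$. Differentiating the first formula in \eqref{schur} twice gives
\[
b_i^T=(r_i^T)^2u,\qquad c_i^T=(r_i^T)^3u^2+(r_i^T)^2\langle\xi,X^3\xi\rangle .
\]

Rosenthal's inequality in Hilbert space~\cite{Pinelis} states that, for independent centered vectors $\zeta_k$ and $q\ge1$,
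\[
\E\Bigl\|\sum_k\zeta_k\Bigr\|^{2q}\le C_q\Bigl(\sum_k\E\|\zeta_k\|^2\Bigr)^q+C_q\sum_k\E\|\zeta_k\|^{2q}.
\]
For a fixed matrix $Y\ge0$, apply it to $\xi_k$ times the $k$-th column of $Y^{1/2}$ to get
\[
\E\langle\xi,Y\xi\rangle^q\le C_q(N^{-1}\tr Y)^q+C_q\,d^{1-q}N^{-1}\sum_kY_{kk}^q .
\]

For $|T|=j$, let $\phi_j(q)$ and $\psi_j(q)$ be the $q$-th moments of $1_{\mathcal E_T}b_i^T/(1+b^T)$ and $1_{\mathcal E_T}c_i^T/(1+c^T)$. By symmetry they do not depend on $T$ or $i$. Both are at most $N^q$. Using $(b^U)^2\le Mc^U$, we obtain
\begin{align*}
\phi_j(q)&\le C_q\bigl(1+d^{1-q}\phi_{j+1}(q)\bigr),\\
\psi_j(q)&\le C_q\bigl(1+\phi_{j+1}(2q)+d^{1-q}\psi_{j+1}(q)\bigr).
\end{align*}
For fixed $q\ge2$ and large $N$ we have $C_qd^{1-q}\le e^{-q}$. Iterating $\lceil\log N\rceil$ times bounds $\phi_j(q)$ by a constant for all $j\le N/2$. The same iteration then bounds $\psi_0(q)$.

On the event in Lemma~\ref{lem-diag} we have $b,c\ge C^{-1}$. Markov's inequality with large $q$ and a union bound thus give \eqref{deloc} at the grid points of $I$, with a factor $N^\epsilon$ for any fixed $\epsilon>0$. Between grid points all quantities change by factors $1+o(1)$. Letting $\epsilon\downarrow0$ slowly with $N$ completes the proof.
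\end{proof}

Let $\GG\subset\DD$ be the set of graphs for which the conclusions of Lemma~\ref{lem-deloc} hold, and write $\EG X:=\E(X1_\GG)$. Then $\PP(\GG)\to1$. For $i\ne k$, let $A'$ be the graph $A$ with the edge $ik$ inserted. Its law has density at most $1/p$ with respect to that of $A$. So \eqref{degree} and $\PP(\DD\setminus\GG)\le N^{-10}$ imply
\begin{equation}\label{boundary}
\PP\bigl(\text{exactly one of $A$, $A'$ lies in }\GG\bigr)\le3N^{-1-\sigma'}.
\end{equation}

\section{Spectrum near the edge}\label{sec4}

Fix $\tau\in(0,1/3)$, and let $B$ be $N^{1/3-\tau}$ or $2N^{1/3-\tau}$. Let $E=E_B$ be the unique $z>\mu_1$ with $b(z)=B$. From now on $R,\eta,r_i,b_i,c_i,m,c$ are evaluated at $z=E$. Put $\delta:=(B/N)^{1/2}$. By \eqref{basic},
\begin{equation}\label{scales}
N^{-2/3}\le\eta\le1,\qquad \frac1{N\eta}\le\delta,\qquad\frac\delta\eta\le B .
\end{equation}
On $\GG$ we thus have $E\in I$. By positive definiteness and \eqref{deloc}, all entries of $R$, $R^2$, $R^3$ and $R^4$ are $\tO(1)$, $\tO(B)$, $\tO(c)$ and $\tO(c/\eta)$, respectively. Moreover $B^2\lesssim c$ and $B\lesssim1/\eta$.

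\subsection{Adding one edge}
Call $(i,k)$ \emph{admissible} if $i\ne k$, $A_{ik}=0$, and both $A$ and $A'$ lie in $\GG$. Primed quantities refer to $A'$ at its own point $E'$. Let $J$ be the $N\times2$ matrix whose columns are the $i$-th and $k$-th coordinate vectors, and write $[X]:=J^\T XJ$. Abbreviate
\[
x:=r_i,\qquad y:=r_k,\qquad t:=xy/d,\qquad e_{ik}:=|R_{ik}|+\delta,
\]
and note that $\Av_{ik}e_{ik}^2\le4\delta^2$. Finally, set
\[
\Gamma:=\frac1{1-t}\begin{pmatrix}1&hx\\hy&1\end{pmatrix},\qquad
W:=\frac1{1-t}\begin{pmatrix}h^2y&h\\h&h^2x\end{pmatrix}.
\]

\begin{lemma}\label{lem-edge}
For admissible $(i,k)$ we have $|E'-E|\lesssim1/N$ and $|c'-c|\lesssim\delta c$. Furthermore,
\begin{align}
[R']&=\Gamma\diag(x,y)+\tO(e_{ik}),\label{block1}\\
[R'^2]&=\Gamma[R^2]\Gamma^\T+\tO(e_{ik}B),\label{block2}\\
[R'^3]&=\Gamma\bigl([R^3]+[R^2]W[R^2]\bigr)\Gamma^\T+\tO(e_{ik}c),\label{block3}\\
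N(E'-E)&=c^{-1}\tr\bigl(W[R^3]\bigr)+\tO(e_{ik}+B^2/c).\label{shift}
\end{align}
\end{lemma}

\begin{proof}
We have $H'=H+JVJ^\T$ with $V:=\bigl(\begin{smallmatrix}0&h\\h&0\end{smallmatrix}\bigr)$. At $z=\mu_1+N^{-3/4}$, \eqref{diag1} gives $\|R^{1/2}JVJ^\T R^{1/2}\|\le2M|h|<1$, so $z-H'>0$. Hence $E-\mu_1'\ge\eta/2$, and the bounds defining $\GG$ apply to $A'$ for $|z-E|\le\eta/4$.

Let a star denote quantities of $A'$ at $z=E$. With $\Gamma_*:=(1-[R]V)^{-1}$ and $W_*:=V\Gamma_*$, the resolvent identity gives
\begin{equation}\label{woodbury}
R_*=R+RJW_*J^\T R,\qquad J^\T R_*=\Gamma_*J^\T R.
\end{equation}
Replacing $[R]$ by its diagonal turns $\Gamma_*$ and $W_*$ into $\Gamma$ and $W$, with errors $O(|R_{ik}|)$.

Squaring and cubing the first identity in \eqref{woodbury}, we find
\begin{align*}
N(b_*-B)&=2\tr\bigl(W_*[R^3]\bigr)+\tO(B^2)=\tO(c),\\
N(c_*-c)&=\tO\bigl(c/\eta+Bc+B^3\bigr)=\tO(c/\eta).
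\end{align*}
So $c_*=c(1+\tO(\delta))$. For $|z-E|\le\eta/4$, the derivative in $z$ of $N^{-1}\tr(z-H')^{-2}$ equals $-2c_*(1+O(|z-E|/\eta))$. It follows that $|E'-E|\lesssim1/N$, and then that
\[
E'-E=\frac{b_*-B}{2c}\bigl(1+\tO(\delta)\bigr).
\]
This proves \eqref{shift}.

By \eqref{woodbury}, we have exactly $[R_*]=\Gamma_*[R]$, $[R_*^2]=\Gamma_*[R^2]\Gamma_*^\T$ and
\[
[R_*^3]=\Gamma_*\bigl([R^3]+[R^2]W_*[R^2]\bigr)\Gamma_*^\T .
\]
Moving from $E$ to $E'$ changes each eigenvalue of the resolvent by a factor $1+\tO(1/(N\eta))=1+\tO(\delta)$. The entries of $R_*$, $R_*^2$, $R_*^3$ therefore change by $\tO(\delta)$, $\tO(\delta B)$, $\tO(\delta c)$. The remaining claims follow.
\end{proof}

We will insert these formulas into the following summation by parts.

\begin{lemma}\label{lem-parts}
Let $X_{ik}$, $Y_{ik}$ and $Z_{ik}\ge0$ be functions of the graph, with $|X_{ik}|,|Y_{ik}|\le K$ on $\GG$ for a number $K$. Suppose that $|X_{ik}'-X_{ik}-Y_{ik}|\le Z_{ik}$ for admissible $(i,k)$. Then
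\begin{equation}
\Bigl|\,\EG\Bigl(\Av_i\sum_kH_{ik}X_{ik}-h^{-1}\Av_{ik}Y_{ik}\Bigr)\Bigr|\lesssim\EG\Av_{ik}Z_{ik}+\frac KN .
\end{equation}
\end{lemma}

\begin{proof}
For $i\ne k$ and any function $f$ of the graph,
\[
\E\bigl((A_{ik}-p)f\bigr)=p\,\E\bigl((1-A_{ik})(f'-f)\bigr).
\]
Apply this to $f=1_\GG X_{ik}$, use $hp=(hN)^{-1}$, and sum over $i\ne k$. Admissible pairs give the stated terms. A pair for which neither graph lies in $\GG$ gives zero. For every other pair, $i=k$, or $A_{ik}=1$, or the event in \eqref{boundary} occurs. The expected proportion of such pairs is $\tO(1/N)$, so they contribute $\tO(K/N)$. The diagonal entries $H_{ii}=-hp$ contribute $\tO(K/N)$ as well.
\end{proof}

\subsection{Test vectors built from the diagonal}
The entries of $A$ are not symmetrically distributed, so some off-diagonal terms do not vanish in expectation. To control them, we show that vectors made from the $r_i$ are nearly orthogonal to the eigenvectors at the edge. For $\ell\ge1$, let $r^\ell:=(r_i^\ell)_i$ and $q_\ell:=N^{-1}\|Rr^\ell\|^2$.

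\begin{lemma}\label{lem-iso}
Uniformly in $\ell\ge1$, we have $\EG\,q_\ell\lesssim(2M)^{2\ell}B^2$.
\end{lemma}

\begin{proof}
Let $g:=r^\ell$, $w:=Rg$ and $v:=R^2g$, so that $q_\ell=\Av_ig_iv_i$. From $Hv=Ev-w$ and $(HR)_{ii}=Er_i-1$ we get $\sum_kH_{ik}(r_iv_k-R_{ik}v_i)=v_i-r_iw_i$. Thus
\begin{equation}\label{iso1}
q_\ell=\Av_ig_ir_iw_i+\Av_i\sum_kH_{ik}X_{ik},\qquad X_{ik}:=g_i(r_iv_k-R_{ik}v_i).
\end{equation}
On $\GG$, the first term is at most $M^{\ell+1}q_\ell^{1/2}$.

For admissible $(i,k)$, we compute $J^\T v'=J^\T R'^2g'$ in three steps.

First, \eqref{woodbury} gives $\sum_j|(R_*)_{jj}-r_j|\lesssim b_i+b_k\lesssim B$. The shift to $E'$ adds $\tO(NB|E'-E|)=\tO(B)$ to this sum. Hence $\|g'-g\|_1\lesssim\ell M^\ell B$, and replacing $g'$ by $g$ costs $\tO(\ell M^\ell B^2)$.

Second, by the spectral theorem and Cauchy--Schwarz, for any $j$,
\[
\bigl|\bigl((R'^2-R_*^2)g\bigr)_j\bigr|\lesssim\frac1N\,(R_*^4)_{jj}^{1/2}\,\|R_*g\|\lesssim\frac{B^{1/2}}{N\eta}\bigl(\|w\|+B^{1/2}|J^\T w|\bigr).
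\]
By \eqref{scales}, this is $\tO\bigl(Bq_\ell^{1/2}+B|J^\T w|\bigr)$.

Third, \eqref{woodbury} gives $J^\T R_*^2g=\Gamma_*\bigl(J^\T v+[R^2]W_*J^\T w\bigr)$.

Altogether, $J^\T v'=\Gamma J^\T v+\tO(\rho_{ik})$, where
\[
\rho_{ik}:=e_{ik}|J^\T v|+B|J^\T w|+Bq_\ell^{1/2}+\ell M^\ell B^2 .
\]
Since $\|v\|\le\|w\|/\eta$ and $\delta/\eta\le B$, we have $\Av_{ik}\rho_{ik}\lesssim Bq_\ell^{1/2}+\ell M^\ell B^2$.

We now combine this with \eqref{block1}. The terms in $v_i$ cancel, because
\[
x(hyv_i+v_k)-hxy(v_i+hxv_k)=x(1-t)v_k .
\]
The outcome is
\[
X_{ik}'-X_{ik}=Y_{ik}+\tO\bigl(\ell(\tfrac32M)^\ell\rho_{ik}\bigr),\qquad Y_{ik}:=x^{\ell+1}\bigl((1-t)^{-\ell-1}-1\bigr)v_k .
\]
As $|v_k|\lesssim NBM^\ell$, Lemma~\ref{lem-parts} applies with $K\lesssim(2M)^{2\ell}NB$.

Expand $Y_{ik}$ in powers of $t$. Since $|\Av_kr_k^sv_k|=N^{-1}|\langle Rr^s,w\rangle|\le(q_sq_\ell)^{1/2}$, we get
\[
|h^{-1}\Av_{ik}Y_{ik}|\le\sqrt d\,M^{\ell+1}\sum_{s\ge1}\binom{\ell+s}s\Bigl(\frac Md\Bigr)^s(q_sq_\ell)^{1/2}.
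\]
Put $n_\ell:=(2M)^{-\ell}(\EG q_\ell)^{1/2}$. Then $n_*:=\sup_{\ell\ge1}n_\ell$ is finite, because $q_\ell\le M^{2\ell}\eta^{-2}$ on $\GG$. Also,
\[
\sum_{s\ge1}\binom{\ell+s}s\Bigl(\frac{2M^2}d\Bigr)^s=\Bigl(1-\frac{2M^2}d\Bigr)^{-\ell-1}-1\le\frac{C\,2^\ell}d .
\]
Taking expectations in \eqref{iso1} and dividing by $(2M)^{2\ell}$ therefore yields
\[
n_\ell^2\le Cd^{-1/2}n_*^2+\tO(Bn_*+B^2).
\]
The supremum over $\ell$ gives $n_*\lesssim B$.
\end{proof}

\subsection{The square-root edge}
We can now evaluate \eqref{wronski}.

\begin{proposition}\label{prop-cubic}
We have $\EG\,c\lesssim B^3$ and, for each $\epsilon\in(0,\tau/2)$,
\begin{equation}
\PP\bigl(\GG\cap\{c\le N^{-\epsilon}B^3\}\bigr)\lesssim N^{-\epsilon}.
\end{equation}
\end{proposition}

\begin{proof}
For symmetric $2\times2$ matrices $P$ and $Q$, define
\[
\Lambda(P):=\frac{P_{11}}x+\frac{P_{22}}y,\qquad \Omega(P,Q):=\Lambda(P)Q_{12}-\Lambda(Q)P_{12}.
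\]
Put $\Omega_{ik}:=\Omega([R^2],[R^3])$. Symmetrizing \eqref{wronski} in $i$ and $k$ gives
\begin{equation}\label{wr2}
2\bigl(c-\Av_ib_i^2/r_i\bigr)=\Av_i\sum_kH_{ik}\Omega_{ik}.
\end{equation}

By \eqref{block1}, inserting the edge divides $x$ and $y$ by $1-t$, up to small errors. Let $\widehat\Lambda:=(1-t)\Lambda$ and $\widehat\Omega:=(1-t)\Omega$ be the corresponding forms. Direct multiplication shows that $\widehat P:=\Gamma P\Gamma^\T$ satisfies
\[
\widehat\Lambda(\widehat P)=\frac{(1+t)\Lambda(P)+4hP_{12}}{1-t},\qquad
\widehat P_{12}=\frac{hxy\,\Lambda(P)+(1+t)P_{12}}{(1-t)^2}.
\]
This linear map of the pair $(\Lambda(P),P_{12})$ has determinant
\[
\frac{(1+t)^2-4t}{(1-t)^3}=\frac1{1-t}.
\]
Hence $\widehat\Omega(\widehat P,\widehat Q)=\Omega(P,Q)/(1-t)$. For admissible $(i,k)$, Lemma~\ref{lem-edge} now yields
\[
\Omega_{ik}'=\frac{\Omega_{ik}+\Omega\bigl([R^2],[R^2]W[R^2]\bigr)}{1-t}+\tO(e_{ik}Bc).
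\]
In the second term of the numerator we drop the off-diagonal entries of $[R^2]$. This gives
\begin{equation}\label{domega}
\Omega_{ik}'-\Omega_{ik}=\frac{t\,\Omega_{ik}}{1-t}+\frac{h\,b_ib_k}{(1-t)^2}\Bigl(\frac{b_i}x+\frac{b_k}y\Bigr)+\tO\bigl(e_{ik}Bc+B^2|(R^2)_{ik}|\bigr).
\end{equation}

We use \eqref{domega} with two weights $\chi=\chi(c)$. In the first case, $\chi:=1$ and $\bar\chi:=1$. In the second, we put $c_0:=N^{-\epsilon}B^3$, let $\chi$ be $1$ on $[0,c_0]$, $0$ on $[2c_0,\infty)$ and linear in between, and let $\bar\chi:=1_{\{c\le3c_0\}}$. In both cases Lemma~\ref{lem-edge} gives $|\chi(c')-\chi(c)|\lesssim\delta\bar\chi$. Multiplying $\Omega_{ik}$ by $\chi$ therefore multiplies the main terms of \eqref{domega} by $\chi$ and its error term by $\bar\chi$.

To estimate the errors, let $\omega:=(\tr R^4)^{1/2}/(NB)$. Then $\omega\le1$ and $\omega\le(Nc)^{2/3}/(NB)$. On $\{\bar\chi=1\}$ we thus have $\omega\le\bar\omega$, where $\bar\omega:=1$ in the first case and $\bar\omega:=6N^{-\tau}$ in the second. Using $\eta^{-2}\le NB\omega$ and $c\le B/\eta$, we find
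\[
\Av_{ik}\bigl(e_{ik}Bc+B^2|(R^2)_{ik}|\bigr)\le\frac{2\delta B^2}\eta+B^3\omega\le3B^3\omega^{1/2}.
\]

For the first term on the right of \eqref{domega}, a geometric series gives
\begin{align*}
\Av_{ik}\frac{t\,\Omega_{ik}}{1-t}
&=\frac2{N^2}\sum_{\ell\ge1}d^{-\ell}\sum_ir_i^{\ell-1}\Bigl(b_i(R^3r^\ell)_i-c_i(R^2r^\ell)_i\Bigr)\\
&\lesssim\frac1N\Bigl(\frac B{\eta^2}+\frac c\eta\Bigr)\sum_{\ell\ge1}\Bigl(\frac Md\Bigr)^\ell q_\ell^{1/2}
\lesssim B^2\omega\sum_{\ell\ge1}\Bigl(\frac Md\Bigr)^\ell q_\ell^{1/2}.
\end{align*}
By Lemma~\ref{lem-iso}, this term contributes $\tO(B^3\bar\omega)$ in expectation.

The second term on the right of \eqref{domega}, averaged and divided by $2h$, equals
\[
\Xi:=\Av_{ik}\frac{b_i^2b_k}{r_i(1-t)^2}.
\]
On $\GG$ we have $B^3/M\le\Xi\lesssim B^3$, the lower bound by Jensen's inequality.

We apply Lemma~\ref{lem-parts} to $X_{ik}:=\chi\Omega_{ik}$. Here $K\lesssim B^2(NB)^{1/2}$, so $K/N\lesssim B^3\bar\omega^{1/2}$. Together with \eqref{wr2}, this proves
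\begin{equation}\label{cubic}
\Bigl|\EG\Bigl[\chi\,\bigl(c-\Av_ib_i^2/r_i-\Xi\bigr)\Bigr]\Bigr|\lesssim B^3\bar\omega^{1/2}.
\end{equation}
In the first case, \eqref{cubic} gives $\EG c\lesssim B^3$. In the second case it gives
\[
M^{-1}B^3\,\PP\bigl(\GG\cap\{c\le c_0\}\bigr)\le\EG(\chi\,\Xi)\le2c_0+\tO(B^3N^{-\tau/2}),
\]
which is the other claim.
\end{proof}

For the rest of the paper, $B:=N^{1/3-\tau}$.

\begin{corollary}\label{cor}
Let $\epsilon\in(0,\tau/2)$. On $\GG$, outside an event of probability $\tO(N^{-\epsilon})$,
\begin{equation}\label{cor1}
\frac{\tr R^6}{(\tr R^3)^2}\le8N^{-\tau}
\end{equation}
and
\begin{equation}\label{cor2}
E-\mu_k\le2N^\epsilon B^{-2}\qquad\text{for all }k\le\tfrac1{16}N^{3\tau-4\epsilon}.
\end{equation}
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop-cubic} to $B$, and to $2B$ together with Markov's inequality. We may then assume that $c\ge N^{-\epsilon}B^3$ and $c(E_{2B})\le N^\epsilon B^3$. Since $\partial_zb=-2c$ and $c$ decreases in $z$,
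\[
\eta\ge E_B-E_{2B}\ge\frac B{2c(E_{2B})}\ge\tfrac12N^{-\epsilon}B^{-2}.
\]
Hence $Nc\eta^3\ge\frac18N^{3\tau-4\epsilon}$. The left side of \eqref{cor1} is at most $(Nc\eta^3)^{-1}$, which proves \eqref{cor1}.

The eigenvalues with $E-\mu_k>2N^\epsilon B^{-2}$ contribute at most $\frac12N^{-\epsilon}B^2\tr R^2\le\frac12Nc$ to $\tr R^3=Nc$. Each of the others contributes at most $\eta^{-3}$, so there are at least $\frac12Nc\eta^3$ of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-spacing}]
Let $k:=\lfloor N^\theta\rfloor$. By \eqref{interlace},
\[
\mu_2-\mu_k\le d^{-1/2}(\lambda_1^\pm-\lambda_k^\pm)\le\mu_1-\mu_{k+1}.
\]
Take $\tau>\theta/3$ and $\epsilon$ small. By \eqref{cor2}, the right side is at most $2N^{-2/3+2\tau+\epsilon}$ with probability tending to one.

Now take $\tau<\theta/3$. From $k(E-\mu_k)^{-2}\le NB$ we get $E-\mu_k\ge\frac12N^{(\theta-3\tau)/2}B^{-2}$. For small $\epsilon$, \eqref{cor2} shows that $E-\mu_2$ is of smaller order. So the left side is at least $B^{-2}=N^{-2/3+2\tau}$ with probability tending to one. Letting $\tau\to\theta/3$ from both sides, and $\epsilon\downarrow0$, finishes the proof.
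\end{proof}

\section{Gaussian limit law}\label{sec5}

Fix $\tau\in(0,1/12)$. We will show that inserting an edge moves $E$ by an asymptotically deterministic amount. Write
\[
\hat c_i:=c_i/c,\qquad \hat e_{ik}:=e_{ik}+\frac{|(R^3)_{ik}|}c+\frac{B^2}c .
\]
On $\GG$ both quantities are $\tO(1)$, and $\Av_i\hat c_i=1$. The average of $(R^3)_{ik}^2/c^2$ is the left side of \eqref{cor1}. Proposition~\ref{prop-cubic} and Corollary~\ref{cor}, with $\epsilon=\tau/4$, therefore give
\begin{equation}\label{ehat}
\EG\Av_{ik}\hat e_{ik}^2\lesssim N^{-\tau/4}.
\end{equation}
We first identify the coefficients in \eqref{shift}.

\begin{lemma}\label{lem-coef}
Both $\EG\Av_i(r_i-1)^2$ and $\EG\Av_i(\hat c_i-1)^2$ tend to zero.
\end{lemma}

\begin{proof}
For $j\in\{0,1\}$, let $X_{ik}:=\hat c_i^{\,j}(R^3)_{ik}/c$. Then $X_{ik}=\tO(\hat e_{ik})$ on $\GG$. For admissible pairs, \eqref{block3} and $|c'-c|\lesssim\delta c$ give $X_{ik}'=Y_{ik}+\tO(\hat e_{ik})$, where
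\[
Y_{ik}:=\Bigl(\frac{\hat c_i+h^2x^2\hat c_k}{(1-t)^2}\Bigr)^j\,\frac{h(y\hat c_i+x\hat c_k)}{(1-t)^2}.
\]
Note that
\[
h^{-1}Y_{ik}=\hat c_i^{\,j}(y\hat c_i+x\hat c_k)+O\bigl(d^{-1}(\hat c_i+\hat c_k)^{j+1}\bigr).
\]
On the other hand, $\sum_kH_{ik}X_{ik}=\hat c_i^{\,j}(E\hat c_i-b_i/c)$, and $b_i/c\lesssim1/B$. Put $s:=\Av_i\hat c_i^2\ge1$. Lemma~\ref{lem-parts} and \eqref{ehat} yield, for $j=0$ and $j=1$ respectively,
\begin{align}
\EG(E-2m)&=o(1),\label{virial}\\
\EG\bigl((E-m)s\bigr)&=\EG\Av_ir_i\hat c_i+O(d^{-1})\,\EG s+o(1).\label{second}
\end{align}

By Lemma~\ref{lem-diag}, $E-2m=m^{-1}-m+o(1)$ and $m\le1+o(1)$ on $\GG$. So \eqref{virial} forces $\EG|m-1|\to0$, and the first claim follows from \eqref{diag2}.

The same lemma gives $E-m\ge1-o(1)$ and $\Av_ir_i\hat c_i\le1+o(1)s$ on $\GG$. Hence \eqref{second} implies $\EG s\le1+o(1)$. Since $\Av_i(\hat c_i-1)^2=s-1$ and $\PP(\GG)\to1$, the second claim follows.
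\end{proof}

\begin{proposition}\label{prop-linear}
Let $\vartheta_N$ be a median of $E-\bar d/d$. Then
\begin{equation}
F:=\sqrt{Nd}\,\bigl(E-\bar d/d-\vartheta_N\bigr)\longrightarrow0\qquad\text{in probability}.
\end{equation}
\end{proposition}

\begin{proof}
Inserting an edge increases $\bar d/d$ by $2/(Nd)$. For admissible pairs, \eqref{shift} therefore gives
\[
\sqrt{Nd}\,(F'-F)=\frac{y\hat c_i+x\hat c_k}{1-t}-2+\tO(\hat e_{ik}).
\]
By Lemma~\ref{lem-coef}, \eqref{ehat} and \eqref{diag1}, the square of the right side tends to zero under $\EG\Av_{ik}$.

Let $\Phi:=1_\GG\max\{-1,\min\{F,1\}\}$. Reveal the pairs $i<k$ one at a time, and write $\Phi-\E\Phi$ as the sum of the resulting martingale increments. By Jensen's inequality, the increment belonging to $ik$ has second moment at most $p\,\E\bigl((1-A_{ik})(\Phi'-\Phi)^2\bigr)$; this is the Efron--Stein bound. We have $|\Phi'-\Phi|\le|F'-F|$ for admissible pairs, and \eqref{boundary} takes care of the rest. Thus
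\[
\operatorname{Var}(\Phi)\le Nd\,\E\Av_{ik}\bigl(1_{\{(i,k)\text{ admissible}\}}(F'-F)^2\bigr)+3dN^{-\sigma'}\longrightarrow0 .
\]
Since zero is a median of $F$ and $\PP(\GG)\to1$, this forces $\E\Phi\to0$. Hence $\Phi\to0$ in probability, and so does $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-linear}]
Choose $\tau\in(\theta/3,1/12)$, and $\epsilon\in(0,\tau/2)$ with $3\tau-4\epsilon>\theta$ and $2\tau+\epsilon<1/6$. By \eqref{interlace} and \eqref{cor2}, with probability tending to one,
\[
\max_{1\le k\le N^\theta}\bigl|\lambda_k^\pm-\sqrt d\,E\bigr|\le2\sqrt d\,N^{-2/3+2\tau+\epsilon}=o(N^{-1/2}).
\]
Proposition~\ref{prop-linear} now gives the claim, with $L_N^\pm:=\sqrt d\,\vartheta_N+\E\bar d/\sqrt d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-clt}]
The number of edges, $N\bar d/2$, is binomial with variance $(1+o(1))Nd/2$. Hence $\sqrt{N/2}\,(\bar d-\E\bar d)/\sqrt d$ is asymptotically standard normal. By Theorem~\ref{thm-linear}, so is $\sqrt{N/2}\,(\lambda_1^\pm-L_N^\pm)$. The limit law has zero as its only median, so $\med(\lambda_1^\pm)=L_N^\pm+o(N^{-1/2})$.
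\end{proof}

\end{document}
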